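\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\one{\mathbf{1}}
\def\calB{\mathcal{B}}
\def\calC{\mathcal{C}}
\def\calF{\mathcal{F}}
\def\calL{\mathcal{L}}
\def\calN{\mathcal{N}}
\def\calS{\mathcal{S}}
\def\calT{\mathcal{T}}
\def\eps{\varepsilon}

\begin{document}

\title{A single threshold between blocking and linear spreading for bistable invasions in a random landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a trait with bistable dynamics, such as a {\it Wolbachia} infection in mosquitoes, released in a bounded region of a random landscape. Variations of the host density and of the habitat can stop the resulting front. In two or more dimensions the front can also go around obstacles, so an invasion that is never stopped might still slow down indefinitely.

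We prove that there is no such intermediate phase. The model is a reaction-diffusion equation in $\RR^d$, $d\ge2$, whose drift and reaction are built from Poisson processes, and in which the best habitat, however rare, cannot stop a front. Below a critical value of the fitness parameter, every bounded region is enclosed by a stationary barrier. Above it, large releases spread at positive speed and, outside a countable set of parameters, their asymptotic shape is a deterministic ball.

The main step shows that an invasion cannot travel far while occupying only a small fraction of space.
\end{abstract}

\section{Introduction}

Programs that introduce {\it Wolbachia} into {\it Aedes} mosquitoes in order to curb dengue rely on a threshold effect. The infection disappears when it is rare and goes to fixation when it is frequent enough, so that a release made in one district can expand as a wave \cite{BT}. Anyone planning such a release needs to know whether the wave will keep going, and how fast. The answer depends on a landscape that changes from street to street and is known only statistically.

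The frequency $p(t,x)$ of the infection is classically described \cite{Barton,BT} by
\begin{equation}\label{eq:intro}
\partial_t p-\Delta p-2\frac{\nabla N\cdot\nabla p}{N}=f(x,p),
\end{equation}
where $N(x)$ is the density of hosts and $f$ is bistable. Nadin, Strugarek and Vauchelet \cite{NSV} studied \eqref{eq:intro} on the line, with $f$ independent of $x$. They characterized the exponential ramps of $N$ that stop a front, in terms of stationary solutions called barriers. Blocking criteria have since been obtained for other drifts \cite{Eberle} and for variable carrying capacities \cite{LVZ}. Related results hold for cylinders of varying section \cite{BBC}, perforated walls \cite{BHM} and periodic domains \cite{DR}. In these works the obstacle is prescribed. In a disordered landscape of dimension at least two, the front meets obstacles of all sizes, is held by some of them and bypasses others.

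\bigskip

This is an instance of the depinning problem. An interface in a random medium is typically pinned under a weak driving force \cite{DDS} and moves at positive speed under a strong one. The basic question is whether a single threshold separates the two regimes. It does in a discrete height model \cite{BoTe}, whereas other media have an intermediate phase in which the interface advances forever at zero speed \cite{DS}. For curvature-driven interfaces in the plane, Fischer and Ingmanns recently proved homogenization under an assumption of minimal speed \cite{FI1}. They derived that assumption from a finite-size criterion, which they verified for sparse obstacles \cite{FI2}, and left open how far down in the driving force it holds. For reaction-diffusion equations, stochastic homogenization was proved for ignition reactions \cite{LZ}, which do not block.

We answer the question for localized releases in \eqref{eq:intro}, in every dimension $d\ge2$, for a class of Poisson landscapes. As soon as the parameter exceeds the last value at which barriers exist, large releases spread linearly. We also obtain their asymptotic shape. To our knowledge, this had not been proved for any bistable equation in a random medium of $\RR^d$, $d\geq 2$.

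In Bernoulli percolation the corresponding statement follows from the theorems of Grimmett and Marstrand \cite{GM} and of Antal and Pisztora \cite{AP}; see also \cite{DERST}. Their proofs use the fact that the cluster of a set is the union of the clusters of its points. This fails for \eqref{eq:intro}, since two releases may together cross an obstacle that stops each of them. Bezuidenhout and Gray \cite{BG} treated systems without this additivity, but in an oriented setting, where growth always enters unexplored territory. A second difficulty is that $p$ is not monotone in $N$, so the FKG inequality does not apply to the density field.

Our proof first shows that an unblocked invasion fills a positive fraction of space. The OSSS inequality \cite{OSSS}, brought to percolation in \cite{DRT} and to Poisson processes in \cite{LPY}, says that an event decided by looking at few variables is very sensitive to the parameter. We apply it to a hypothetical thin invasion. This requires that no single site be likely to be invaded, even given the surrounding landscape. We obtain this by moving the Poisson points with a volume-preserving map of small distortion, which preserves their law and almost preserves the equation. The device is akin to the statistical tilt symmetry used in the physics of depinning. Talagrand's inequality \cite{Tal,CEL} then replaces the FKG inequality, in the spirit of \cite{MRV}. Once the invaded set is known to be dense, seeds are regenerated by sprinkling, as in \cite{GM}, and a static renormalization applies.

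The results are stated and interpreted in Section~\ref{sec:results}. Section~\ref{sec:recall} collects known facts. We prove the density estimate in Section~\ref{sec:density} and deduce the main theorem in Section~\ref{sec:spread}. Section~\ref{sec:dis} discusses the limits of the result.

\section{Main results}\label{sec:results}

\subsection{Statement of the results}

\subsubsection{The random landscape}

Let $d\ge2$. We write $B_\rho(x)$ for open balls and $B_\rho=B_\rho(0)$. Fix $\beta\in\RR$ and radial functions $\phi,\psi\in C_c^\infty(B_{1/2})$ with $0\le\phi\le1$, $\phi=1$ on $B_{1/4}$, $\psi\ge0$ and $\int\psi=1$. Let $\omega=(\Pi_1,\Pi_2)$ be a pair of independent Poisson processes on $\RR^d\times(0,1)$, with intensities $\nu_b\,dy\,dm$, where $\nu_b>0$ for $b=1,2$. A point $(y,m)$ is a patch with center $y$ and mark $m$. With $\sup\emptyset=0$, set
\[
A_b(x)=\sup_{(y,m)\in\Pi_b}m\,\phi(x-y),\qquad a=\psi*A_1,\qquad N=\exp\big(\tfrac\beta2\,\psi*A_2\big).
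\]
The field $a\in[0,1]$ is the quality of the habitat for the infection. We study
\begin{equation}\label{eq:main}
\partial_tp=\calL p+f(\lambda,a(x),p),\qquad \calL p:=\Delta p+2\frac{\nabla N\cdot\nabla p}{N}=\frac{\operatorname{div}(N^2\nabla p)}{N^2}.
\end{equation}
The fitness parameter $\lambda$ ranges over an open interval $\Lambda$, and $f\in C^1(\Lambda\times[0,1]^2)$. Let $\calN$ be the set of all functions $\exp(\frac\beta2\psi*A)$ with $A:\RR^d\to[0,1]$ measurable. We assume the following for all $\lambda\in\Lambda$.

\begin{itemize}
\item[(H1)] For every $a$, we have $f=0$ and $\partial_pf<0$ at $p=0$ and at $p=1$.
\item[(H2)] $f$ is nondecreasing in $a$, and strictly increasing in $\lambda$ when $0<p<1$.
\item[(H3)] $\int_0^1f(\lambda,1,p)\,dp>0$, and for every $N\in\calN$ the only stable solutions $V:\RR^d\to[0,1]$ of $\calL V+f(\lambda,1,V)=0$ are $0$ and $1$.
\end{itemize}
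Here stable means that $\int N^2(|\nabla\varphi|^2-\partial_pf(\lambda,1,V)\varphi^2)\ge0$ for all $\varphi\in C_c^\infty(\RR^d)$. Hypothesis (H3) says that a front cannot be stopped inside the best habitat $a=1$. It puts no restriction on the typical habitat, since $\nu_1$ may be arbitrarily small.

\subsubsection{Results on the transition}

\begin{definition}
A \emph{release} is a solution of \eqref{eq:main} whose initial datum has values in $[0,1]$ and compact support. The \emph{maintained release} $v_r$ equals $1$ on $\overline B_r$ and solves \eqref{eq:main} outside $\overline B_r$ with initial datum $0$. It increases in time to a stationary function $V_r$. If $V_r\to0$ at infinity, we call $V_r$ a \emph{barrier enclosing} $B_r$.
\end{definition}

A release starting in $B_r$ stays below $v_r$. For a unit vector $e$, define
\begin{equation}\label{eq:c}
c(\lambda)=\sup_{r\ge1,\ 0<\delta<1}\ \limsup_{t\to\infty}\ \frac1t\sup\{x\cdot e:\ v_r(t,x)\ge\delta\}.
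\end{equation}
This quantity is unchanged when $\omega$ is translated, so it is almost surely constant. By isotropy it does not depend on $e$. It is nondecreasing in $\lambda$, and we denote its left limit by $c(\lambda^-)$.

\begin{theorem}\label{thm:main}
Assume (H1)--(H3). There is a deterministic $\lambda_c\in[\inf\Lambda,\sup\Lambda]$ with the following properties.
\begin{enumerate}
\item If $\lambda<\lambda_c$, then almost surely every ball is enclosed by a barrier, which decays exponentially at infinity.
\item If $\lambda>\lambda_c$, then $0<c(\lambda^-)\le c(\lambda)<\infty$. Almost surely there is $\rho<\infty$ such that every release initially equal to $1$ on $B_\rho$ satisfies
\begin{align}
&\liminf_{t\to\infty}\ t^{-d}\,\big|\{x\in tB:\ p(t,x)>3/4\}\big|>0&&\text{for every ball }B\subset B_{c(\lambda^-)},\label{eq:inner}\\
&\lim_{t\to\infty}\ \sup_{|x|\ge ct}p(t,x)=0&&\text{for every }c>c(\lambda).\label{eq:outer}
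\end{align}
\end{enumerate}
\end{theorem}

The first point essentially defines $\lambda_c$. The content of the theorem is that the second holds for every larger $\lambda$. We do not claim that $p\to1$ behind the front, because the front may leave uninvaded pockets. Since a monotone function has at most countably many jumps, we get a shape theorem.

\begin{corollary}
For all $\lambda>\lambda_c$ outside a countable set, almost surely, the releases of Theorem~\ref{thm:main} satisfy $t^{-1}\{x:p(t,x)>3/4\}\to\overline B_{c(\lambda)}$ in Hausdorff distance.
\end{corollary}

\subsubsection{Results on the hypotheses}

\begin{proposition}\label{prop:H3}
Hypothesis (H3) holds in each of the following cases.
\begin{enumerate}
\item The dimension is arbitrary, $f(\lambda,1,\cdot)$ has exactly three zeros, all simple, and positive integral, and $|\beta|\le\beta_0$. The constant $\beta_0>0$ can be chosen uniformly for $\lambda$ in a compact set.
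\item $d=2$, $\beta$ is arbitrary, and $f(\lambda,1,p)=p(1-p)(p-\theta)$ with $0<\theta\le\theta_*$, where $\theta_*\in(0,1/2)$ depends only on $\beta$ and $\psi$.
\end{enumerate}
\end{proposition}

The first case includes every model with constant $N$ whose best habitat is an unbalanced bistable reaction of this kind. The second gives an explicit model in which both phases occur.

\begin{corollary}\label{cor:cubic}
Let $d=2$, let $\beta$ and $\nu_2$ be arbitrary, and for $\lambda\in(0,1)$ let
\[
f=p(1-p)(p-\theta(x)),\qquad\theta(x)=(1-\lambda)\big(1-(1-\theta_*)a(x)\big).
\]
Then Theorem~\ref{thm:main} applies and $\lambda_c\le1-\theta_*$. If $\nu_1$ is small enough, then also $\lambda_c\ge\theta_*$.
\end{corollary}

\subsection{Biological interpretation}

In a landscape with short-range statistics, a bistable invasion has two robust outcomes. Either a closed stationary front forms around the release area, whatever its size, or a large enough release advances at a positive rate in all directions. A front that creeps on forever at vanishing speed, or that progresses only along a few corridors, cannot persist over an interval of fitness values.

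The critical value depends on the statistics of the landscape and not on its details. The size of the release needed for success does depend on the details, because the release area may happen to be surrounded by a local barrier. Above the threshold, enlarging the release always overcomes this.

\section{A brief review of the tools}\label{sec:recall}

\subsection{Consequences of the comparison principle}

The coefficients of \eqref{eq:main} and their derivatives in $x$ are bounded uniformly in $\omega$. Their values at $x$ depend only on the patches centered in $B_1(x)$. By (H1) there are $h,\kappa>0$ such that $f(\lambda,a,p)\le-\kappa p$ for $0\le p\le h$.

\begin{lemma}\label{lem:basic}
There are $C,\gamma,c_0>0$ such that the following holds for all $r$ and $t>0$.
\begin{enumerate}
\item $v_r(t,x)\le e^{r+c_0t-|x|}$.
\item If $v_r(t,\cdot)\le h$ on $B_\ell(x)$, then $v_r(t,x)\le Ce^{-\gamma\ell}$.
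\item Every connected component of $\{v_r(t,\cdot)>h\}$ meets $\overline B_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $v_r$ is nondecreasing in time. For the first point, compare it with $e^{r+c_0t-x\cdot e}$ for each unit vector $e$. For the second, compare it in $B_\ell(x)$ with $y\mapsto h\exp(\gamma(\sqrt{1+|y-x|^2}-\ell))$, a supersolution of $\calL-\kappa$ for small $\gamma$. For the third, compare it with the constant $h$ in a component that does not meet $\overline B_r$.
\end{proof}

\subsection{Two inequalities on product spaces}

Let $g$ be a bounded function of finitely many independent variables $\omega_i$. We write $g^{(i)}$ for its value after $\omega_i$ has been resampled. An algorithm reveals the variables one at a time, choosing each according to those already seen.

\begin{proposition}[\cite{OSSS}]\label{prop:osss}
If an algorithm determines the event $H$ and reveals $\omega_i$ with probability $\delta_i$, then
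$\operatorname{Cov}(\one_H,g)\le\sum_i\delta_i\,\EE|g-g^{(i)}|$.
\end{proposition}

We recall the proof, which is valid for general probability spaces. Run the algorithm on $\omega$, and let $\omega^j$ be $\omega$ with the first $j$ revealed variables resampled. At the last step $J$, the configuration $\omega^J$ has the law of $\omega$ and is independent of $H$. So the covariance equals $\EE[\one_H(g(\omega^0)-g(\omega^J))]$. Given that $\omega_i$ is revealed at step $j$, the pair $(g(\omega^{j-1}),g(\omega^j))$ has the law of $(g,g^{(i)})$. Summing over $j$ gives the bound.

\begin{proposition}[\cite{Tal}, {\cite[Theorem 1]{CEL}}]\label{prop:tal}
Suppose that the $\omega_i$ are identically distributed in a finite set and that $0\le g\le1$. Then, with $C$ depending only on their law,
\[
\operatorname{Var}g\le C\sum_i\frac{I_i}{\log(e/I_i)},\qquad I_i=\EE|g-g^{(i)}|.
\]
\end{proposition}

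The cited inequality has the terms $\|\Delta_i\|_2^2/(1+\log(\|\Delta_i\|_2/\|\Delta_i\|_1))$, where $\Delta_i$ is $g$ minus its average over $\omega_i$. The form above follows from $\|\Delta_i\|_2^2\le\|\Delta_i\|_1\le I_i$.

\subsection{Highly supercritical percolation}

We use the following standard consequence of the Peierls argument; see \cite{LSS,AP}.

\begin{proposition}\label{prop:perco}
There is $\delta_0(d)>0$ with the following property. Consider a stationary site percolation on $\ZZ^d$ with range of dependence at most $7$, in which a site is open with probability at least $1-\delta_0$. Then there is almost surely a unique infinite open cluster $\calC$. The diameter of the component of $0$ in $\ZZ^d\setminus\calC$ has an exponential tail. The graph distance in $\calC$ satisfies
\[
\PP\big(k,k'\in\calC,\ d_{\calC}(k,k')>u\big)\le Ce^{-u/C}\qquad\text{for }u\ge C|k-k'|.
\]
\end{proposition}

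\section{Proofs for the density of the invaded set}\label{sec:density}

Let $\lambda_c$ be the supremum of the $\lambda$ for which almost surely every ball is enclosed by a barrier, or $\inf\Lambda$ if there is no such $\lambda$. The first point of Theorem~\ref{thm:main} follows from (H2) and Lemma~\ref{lem:basic}. That lemma also gives $c(\lambda)\le c_0$, and \eqref{eq:outer} follows from \eqref{eq:c} applied to finitely many directions. It remains to prove \eqref{eq:inner} and the positivity of the speed.

From now on we fix $\lambda_c<\lambda_0<\lambda$ and write $f(x,p)=f(\lambda,a(x),p)$. Subsections~\ref{subs:prel} to~\ref{subs:infl} set up an auxiliary obstacle problem. The key estimate is in Subsection~\ref{subs:thin}, and Subsection~\ref{subs:lln} makes it hold with high probability.

\subsection{Preliminaries: barriers with a handicap}\label{subs:prel}

Choose $h<1/4$ and $\kappa>0$ such that $\partial_pf\le-\kappa$ on $[0,2h]\cup[1-2h,1]$, for all $a$ and for both $\lambda_0$ and $\lambda$. Extend $f$ by $-\kappa(p-1)$ for $p>1$. There are $\eta\in(0,h/2]$ and $\sigma\in(0,1/8]$ such that
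\begin{equation}\label{eq:margin}
f(\lambda_0,a,p+\eta)\le f(\lambda,a,p)-4\sigma\qquad\text{for all }a,p\in[0,1].
\end{equation}
Indeed, for $p\le h$ or $p\ge1-2h$, adding $\eta$ to $p$ lowers $f$ by at least $\kappa\eta$. For the other values of $p$, use the strict monotonicity in $\lambda$ and take $\eta$ small. For use in Section~\ref{sec:spread}, we take $\sigma<\int_0^1f(\lambda,1,p)\,dp$. Finally we choose $\tau\in(0,\eta]$ such that $f(\lambda,a,p)<\sigma$ whenever $p\ge1-\tau$. In this section, $C$ denotes constants that depend only on the model and on these choices.

Let $r\ge2$, let $O\supset\overline B_{r+1}$ be a bounded open set, and let $s\ge0$. We denote by $\calS_s(O)$ the set of $w\in H^1(O)$ such that
\[
0\le w\le1,\qquad w\ge1-\tau\text{ on }B_r,\qquad\calL w+f(x,w)\le s\ \text{ weakly in }O\setminus\overline B_r.
\]
We call $s$ the \emph{handicap}. It absorbs perturbations, and it makes $0$ a strict supersolution, so that the problem becomes local.

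\begin{lemma}\label{lem:obstacle}
The set $\calS_s(O)$ has a least element $U_s^O$. It belongs to $H_0^1(O)$, equals $1-\tau$ on $B_r$, and depends only on the coefficients in $O\setminus B_r$. It is nonincreasing in $s$ and nondecreasing in $O$.

Let $R\ge r+2$, $\Omega=B_R\setminus\overline B_r$, $s\le1$ and $U_s=U_s^{B_R}$. Then
\[
\calL U_s+f(x,U_s)=s\,\one_{\{U_s>0\}}\quad\text{and}\quad|\nabla U_s|\le C\quad\text{a.e. in }\Omega,
\]
and $|D^2U_s|\le C$ at distance at least $1$ from $\partial\Omega$. There is a constant $\ell_1$ such that, if $s\ge\sigma$, $U_s(x_0)>0$ and $\overline B_{\ell_1}(x_0)\subset\Omega$, then $U_s>h$ somewhere in $\overline B_{\ell_1}(x_0)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a Lipschitz constant of $f$ in $p$, and set $U^0=0$. Let $U^{j+1}$ solve the variational inequality for $-\calL+\Gamma$ with right-hand side $\Gamma U^j+f(x,U^j)-s$, among the nonnegative functions of $H^1_0(O)$ equal to $1-\tau$ on $B_r$. The solution of this linear obstacle problem is its least nonnegative supersolution \cite[Chapter II]{KS}. By induction, $U^j$ increases and stays below every element of $\calS_s(O)$, for instance the constant $1$. Its limit solves the nonlinear variational inequality, hence is the least element. The construction also shows that it is measurable in $\omega$. The monotonicity properties follow from minimality.

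In the annulus, $\calL U_s$ is bounded \cite[Chapter IV]{KS}. The $W^{2,q}$ estimates up to the boundary give the equation and a uniform $C^{1,1/2}$ bound. Thus $U_s\ge0$ solves $\Delta U_s=\chi\one_{\{U_s>0\}}$ with $\chi$ uniformly H\"older continuous. The bound on $D^2U_s$ is the interior $C^{1,1}$ estimate for this obstacle problem \cite[Section 2.1]{PSU}.

For the last claim, suppose $U_s\le h$ in $\overline B_{\ell_1}(x_0)$. Then $\calL U_s\ge\sigma$ where $U_s>0$ in this ball. Let $\zeta=\delta(\sqrt{1+|x-x_0|^2}-1)$, with $\delta$ so small that $\calL\zeta<\sigma$. The maximum of $U_s-\zeta$ is positive and cannot be attained inside the ball. So $\zeta<h$ on its boundary, which is false for large $\ell_1$.
\end{proof}

We extend $U_s$ by zero outside $B_R$.

\begin{lemma}\label{lem:survive}
With probability tending to $1$ as $r\to\infty$, for every $R$, the function $U_{4\sigma}$ does not vanish identically on any shell $\{\rho-1<|x|<\rho+1\}\subset\Omega$.
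\end{lemma}

\begin{proof}
Consider the event that, at the parameter $\lambda_0$, some ball is not enclosed by a barrier. It has positive probability and is translation invariant, so it has probability $1$. Hence $B_r$ is not enclosed with probability tending to $1$.

Suppose that $U_{4\sigma}$ vanishes on a shell, and put $w=U_{4\sigma}\one_{B_\rho}$. By \eqref{eq:margin}, $w+\eta$ is a stationary supersolution at $\lambda_0$ outside $\overline B_r$, and $w+\eta\ge1$ on $\overline B_r$. So $V_r\le\eta\le h$ outside $B_\rho$, and $V_r$ is a barrier by Lemma~\ref{lem:basic}.
\end{proof}

\subsection{Deforming the landscape}

For two configurations we set $\|\omega-\omega'\|=\max_b\|A_b-A_b'\|_\infty$. If $\Phi$ is a diffeomorphism of $\RR^d$, then $\Phi\omega$ denotes the configuration in which each $(y,m)$ is replaced by $(\Phi(y),m)$.

\begin{lemma}\label{lem:deform}
Let $s\le1$.
\begin{enumerate}
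\item If $\|\omega-\omega'\|\le\delta$, then $U_{s+C\delta}[\omega']\le U_s[\omega]$.
\item Suppose that $\Phi$ is the identity outside a ball lying in $\Omega$ at distance at least $2$ from $\partial\Omega$, and that $\|D\Phi-\mathrm{Id}\|_\infty+\|D^2\Phi\|_\infty\le\delta\le1/2$. Then $U_{s+C\delta}[\omega]\le U_s[\Phi\omega]\circ\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $a$ and $\nabla\log N$ change by at most $C\delta$. Since $\nabla U_s[\omega]$ is bounded, $U_s[\omega]$ belongs to the class $\calS_{s+C\delta}(B_R)$ of $\omega'$.

In the second case, denote by primes the objects associated with $\Phi\omega$. We have $|\Phi(x)-\Phi(y)-(x-y)|\le\delta|x-y|$. It follows that $|A_b'(\Phi(x)-v)-A_b(x-v)|\le C\delta$ for $|v|\le1/2$, since only patches with $|x-y|\le2$ contribute. Integrating against $\psi(v)$ and $\nabla\psi(v)$ gives
\[
|a'\circ\Phi-a|+|(\nabla\log N')\circ\Phi-\nabla\log N|\le C\delta.
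\]
Let $w=U_s'\circ\Phi$. By the chain rule and the bounds of Lemma~\ref{lem:obstacle},
\[
\calL w+f(\lambda,a,w)\le\big(\calL'U_s'+f(\lambda,a',U_s')\big)\circ\Phi+C\delta\le s+C\delta\quad\text{a.e. in }\Omega.
\]
So $w$ belongs to the class $\calS_{s+C\delta}(B_R)$ of $\omega$.
\end{proof}

\subsection{Influences and exploration}\label{subs:infl}

We regard $\omega$ as the independent family of its restrictions to the cubes $Q_i=i+[0,1)^d$, $i\in\ZZ^d$. Let $\ell_0=3+\sqrt d$. For $z\in\RR^d$ and $0\le s<s+\epsilon\le1$, define
\[
H_z(s)=\{U_s\not\equiv0\text{ in }B_{\ell_0}(z)\},\qquad g_z^{s,\epsilon}=\frac1\epsilon\int_s^{s+\epsilon}\one_{H_z(s')}\,ds'.
\]
The events $H_z(s)$ decrease with $s$. Together with the first point of Lemma~\ref{lem:deform}, this gives
\begin{equation}\label{eq:g}
\one_{H_z(s+\epsilon)}\le g_z^{s,\epsilon}\le\one_{H_z(s)},\qquad|g_z^{s,\epsilon}(\omega)-g_z^{s,\epsilon}(\omega')|\le\frac C\epsilon\|\omega-\omega'\|.
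\end{equation}
For a function $g$ of $\omega$, let
\[
\iota_g(y)=\sum_{b=1,2}\nu_b\int_0^1\EE\big|g(\omega+(y,m)_b)-g(\omega)\big|\,dm,
\]
where $\omega+(y,m)_b$ is $\omega$ with the point $(y,m)$ added to $\Pi_b$.

\begin{lemma}\label{lem:infl}
Let $D$ be a finite union of cubes $Q_i$, and freeze $\omega$ outside $D$. Then $\EE|g-g^{(i)}|\le2\int_{Q_i}\iota_g$ for every bounded $g$ and every $Q_i\subset D$. For $g=g_z^{s,\epsilon}$, we have
$\int_D\iota_g\le C\epsilon^{-1}\PP(H_z(s))$.
\end{lemma}

\begin{proof}
Give independent uniform times in $[0,1]$ to the points of $\omega$ in $Q_i$ and to the points of the resampled copy. At its time, remove each point of the first family and add each point of the second. The configuration has the law of $\omega$ at every fixed time. By the Mecke formula \cite[Chapter 4]{LP}, each family contributes $\int_{Q_i}\iota_g$ to the expected total variation of $g$. This proves the first bound.

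A patch with mark $0$ has no effect, so
\[
|g(\omega+(y,m)_b)-g(\omega)|\le\int_0^1|\partial_{m'}g(\omega+(y,m')_b)|\,dm'.
\]
By the Mecke formula again, $\int_D\iota_g\le\EE\sum_j|\partial g/\partial m_j|$, where the sum runs over the marks of the points in $D$. Given their positions, \eqref{eq:g} shows that $g$ is a $C/\epsilon$-Lipschitz function of these marks for the supremum norm. Hence the sum is at most $C/\epsilon$ almost surely. It vanishes almost surely on $\{g=0\}$, where $g$ is minimal, and $\{g>0\}\subset H_z(s)$.
\end{proof}

\begin{lemma}\label{lem:explore}
Let $D$ be as above, at distance at least $3$ from $B_r$, and freeze $\omega$ outside $D$. There is an algorithm that determines $U_s$ and reveals a cube $Q_i\subset D$ only if $H_i(s)$ occurs.
\end{lemma}

\begin{proof}
At each step, let $O$ be the set of points of $B_R$ at distance more than $1$ from all unrevealed cubes of $D$. The coefficients are known in $O$, hence so is $U_s^O$, and $U_s^O\le U_s$. If $U_s^O$ does not vanish almost everywhere within distance $2$ of some unrevealed cube $Q_i$, reveal the first such cube. In that case $H_i(s)$ occurs. Otherwise the extension of $U_s^O$ by zero belongs to $\calS_s(B_R)$. It is then equal to $U_s$, and the algorithm stops.
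\end{proof}

\subsection{A thin invasion cannot travel far}\label{subs:thin}

\begin{proposition}\label{prop:thin}
For every $\pi_0>0$ there are $\alpha>0$ and $L_0$, independent of $r$ and $R$, with the following property. Let $L\ge L_0$ be an integer and $x_0\in\ZZ^d$. Suppose that $D=x_0+[-L,L)^d$ lies in $\Omega$ at distance at least $3$ from $\partial\Omega$. Then
\[
\PP\big(U_{4\sigma}\not\equiv0\text{ in }B_{L/2}(x_0)\big)\ge\pi_0\quad\Longrightarrow\quad L^{-d}\int_D\PP(H_z(3\sigma))\,dz\ge4\alpha.
\]
\end{proposition}

\begin{proof}
For an integer $k\le L$, let $D(k)=x_0+[-k,k)^d$, and let $\calF_k$ be the $\sigma$-field generated by $\omega$ outside $D(k)$. Put $K=4d+4$. We say that a triple $(k,s,G)$ is \emph{$n$-thin} if $G\in\calF_k$ and
\[
L^{-d}\int_{D(k)}\PP(G\cap H_z(s))\,dz\le n^{-K}.
\]

\medskip\noindent{\bf Claim.} {\it There are constants $C_1,n_0$ with the following property. Let $n_0\le n\le L^{1/4}$ be an integer, and let $(k,s,G)$ be $n$-thin with $k\ge L/2$ and $s\le4\sigma$. Then there is a $2n$-thin triple $(k',s',G')$ such that}
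\[
k-2L/n\le k'\le k,\qquad s\le s'\le s+C_1/n,\qquad G'\subset G,\qquad\PP(G\setminus G')\le1/n.
\]

Let $W=\lceil L/n^3\rceil$, so that $n\le W\le2L/n^3$. Put $k_j=k-jW$ for $0\le j\le n^2$, and $k'=k_{n^2}$. For $j<n^2$ we call $D(k_j)\setminus D(k_{j+1})$ the $j$-th layer, and we define
\[
X_j=L^{-d}\int_{D(k)}\PP(H_z(s)\mid\calF_{k_j})\,dz,\qquad G_j=G\cap\{X_j\le n^{1-K}\}.
\]
Since $G\in\calF_k\subset\calF_{k_j}$, we have $\EE[\one_GX_j]\le n^{-K}$. Therefore $\PP(G\setminus G_j)\le1/n$. Also $G_j\in\calF_{k_j}\subset\calF_{k'}$.

\medskip\noindent{\it Step 1: from a small average to a small probability at every point.}
Let $z\in D(k_{j+1})$ and $0<|z'-z|<W/n$. Put $e=(z'-z)/|z'-z|$, and choose a unit vector $e'\perp e$. Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and let
\[
\Psi(x)=|z'-z|\,\big((x-z)\cdot e'\big)\,\chi\Big(\frac{x-z}{W}\Big).
\]
The vector field $(\partial_{e'}\Psi)e-(\partial_e\Psi)e'$ is divergence free, is supported in $B_W(z)\subset D(k_j)$, and equals $z'-z$ on $B_{W/2}(z)$. Its first and second derivatives are bounded by $C/n$. Its flow $\Phi$ at time $1$ therefore preserves volume and satisfies the assumptions of Lemma~\ref{lem:deform} with $\delta=C/n$. For large $n_0$, it maps $B_{\ell_0}(z)$ onto $B_{\ell_0}(z')$.

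Hence, for $s_1=s+C/n$ with a suitable $C$, if $\omega\in H_z(s_1)$ then $\Phi\omega\in H_{z'}(s)$. Given $\calF_{k_j}$, the configurations $\omega$ and $\Phi\omega$ have the same law. Averaging over $z'$ and using $W/n\ge L/n^4$, we obtain on $G_j$
\begin{equation}\label{eq:reveal}
\PP(H_z(s_1)\mid\calF_{k_j})\le Cn^{4d}X_j\le Cn^{-3}\le n^{-2}\qquad\text{for all }z\in D(k_{j+1}).
\end{equation}

\medskip\noindent{\it Step 2: a layer with little influence.}
Let $g_z=g_z^{s_1,1/n}$ and $s'=s_1+1/n$. For $Q_i\subset D(k)$, put
\[
I_i=L^{-d}\int_{D(k')}\EE\big[\one_G\,|g_z-g_z^{(i)}|\big]\,dz.
\]
Apply Lemma~\ref{lem:infl} given $\calF_k$. Since $H_z(s_1)\subset H_z(s)$, it gives $\sum_iI_i\le Cn^{1-K}$. There are $n^2$ layers, so we can fix $j$ such that the sum of $I_i$ over the $j$-th layer is at most $Cn^{-1-K}$. We take $G'=G_j$.

\medskip\noindent{\it Step 3: the OSSS inequality.}
Let $z\in D(k')$, and work given $\calF_{k_j}$, on the event $G'$. By \eqref{eq:g} and \eqref{eq:reveal},
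\[
\operatorname{Cov}(\one_{H_z(s_1)},g_z\mid\calF_{k_j})=\EE[g_z\mid\calF_{k_j}]\,\big(1-\PP(H_z(s_1)\mid\calF_{k_j})\big)\ge\tfrac12\PP(H_z(s')\mid\calF_{k_j}).
\]
Use Proposition~\ref{prop:osss} with the algorithm of Lemma~\ref{lem:explore} for $U_{s_1}$ and the set $D(k_j)$. By \eqref{eq:reveal}, a cube of $D(k_{j+1})$ is revealed with conditional probability at most $n^{-2}$. For the cubes of the $j$-th layer we bound this probability by $1$. Multiply by $\one_{G'}\le\one_G$, take expectations and integrate in $z$. This gives
\[
L^{-d}\int_{D(k')}\PP(G'\cap H_z(s'))\,dz\le2\big(n^{-2}\cdot Cn^{1-K}+Cn^{-1-K}\big)\le(2n)^{-K}
\]
if $n_0$ is large enough. The claim is proved.

\medskip\noindent{\it Step 4: iteration.}
Fix an integer $n_1\ge\max(n_0,16)$ with $2C_1/n_1\le\sigma$ and $2/n_1\le\pi_0/4$. Let $4\alpha=n_1^{-K}$ and $L\ge n_1^4$. If the conclusion fails, the triple formed by $L$, $3\sigma$ and the sure event is $n_1$-thin. Apply the claim with $n=n_1,2n_1,4n_1,\dots$ as long as $n\le L^{1/4}$. We end with a triple such that $k\ge3L/4$, $s\le4\sigma$, $\PP(G^c)\le\pi_0/4$ and
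\[
L^{-d}\int_{D(k)}\PP(G\cap H_z(s))\,dz\le L^{-K/4}=L^{-d-1}.
\]
If $U_{4\sigma}(x)>0$ for some $x\in B_{L/2}(x_0)$, then $H_z(s)$ occurs for every $z\in B_1(x)\subset D(k)$. This event thus has probability at most $\pi_0/4+C/L$, which is less than $\pi_0$ for large $L$.
\end{proof}

\subsection{Concentration of the density}\label{subs:lln}

From now on $R=20dL$. We say that $U_{2\sigma}$ \emph{touches} $z\in\ZZ^d$ if $U_{2\sigma}\not\equiv0$ in $B_{2\ell_0}(z)$.

\begin{proposition}\label{prop:dense}
There is $\alpha>0$ with the following property. Let $\delta>0$, let $r$ be large enough, and then let the integer $L$ be large enough. If $x_0\in\ZZ^d$ and $9dL\le|x_0|\le11dL$, then with probability at least $1-\delta$, $U_{2\sigma}$ touches at least $2\alpha L^d$ lattice points of $D=x_0+[-L,L)^d$.
\end{proposition}

It is essential that $\alpha$ does not depend on $\delta$.

\begin{proof}
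The shell $\{||x|-|x_0||<1\}$ is covered by at most $C$ rotated copies of $B_{L/2}(x_0)$. By Lemma~\ref{lem:survive} and isotropy, the hypothesis of Proposition~\ref{prop:thin} holds for large $r$, with $\pi_0$ depending only on $d$. Let $\alpha$ be given by that proposition, and put
\[
g_z=g_z^{2\sigma,\sigma},\qquad Y=L^{-d}\int_Dg_z\,dz\in[0,2^d].
\]
Then $\EE Y\ge4\alpha$. If $Y\ge2\alpha$, at least $2\alpha L^d$ unit cubes of $D$ contain a point $z$ for which $H_z(2\sigma)$ occurs, and their corners are touched. It suffices therefore to show that $\operatorname{Var}Y\to0$ as $r\to\infty$, uniformly in $L$ and $x_0$.

We have $\iota_Y\le\iota:=L^{-d}\int_{B_R}\iota_{g_z}\,dz$. By isotropy, the function $\iota$ is radial. It vanishes in $B_{r-1}$, because patches centered there do not affect $U_s$. By Lemma~\ref{lem:infl}, $\int\iota\le C$. A unit cube contains a fraction at most $C/r$ of any sphere centered at $0$ of radius at least $r-1$. Hence
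\begin{equation}\label{eq:deloc}
\sum_i\EE|Y-Y^{(i)}|\le C,\qquad\max_i\EE|Y-Y^{(i)}|\le C/r.
\end{equation}

To apply Proposition~\ref{prop:tal} we discretize. The pair $(A_1,A_2)$ generated by the patches of $Q_0$ alone ranges over a precompact set of continuous functions. Partition this set into finitely many Borel classes of diameter at most $\delta'$. By translation, this assigns independent and identically distributed labels to the cubes. If two configurations have the same labels, then $\|\omega-\omega'\|\le\delta'$.

Let $\widetilde Y$ be the conditional expectation of $Y$ given the labels. By \eqref{eq:g}, $|Y-\widetilde Y|\le C\delta'$. By Jensen's inequality, $\widetilde Y$ also satisfies \eqref{eq:deloc}. Proposition~\ref{prop:tal} gives
\[
\operatorname{Var}Y\le C\delta'^2+\frac{C(\delta')}{\log r}
\]
for large $r$. Let $r\to\infty$ and then $\delta'\to0$.
\end{proof}

\section{Proofs for the spreading}\label{sec:spread}

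Subsection~\ref{subs:ign} shows that a weak signal suffices to invade a large region of good habitat. Subsection~\ref{subs:renorm} combines this with Proposition~\ref{prop:dense} to build a percolating network of relays. Subsections~\ref{subs:time} to~\ref{subs:gather} finish the proof of Theorem~\ref{thm:main}, and Subsection~\ref{subs:examples} treats the examples.

\subsection{Ignition in good habitat}\label{subs:ign}

Let $M$ be a constant larger than the gradient bounds of Lemma~\ref{lem:obstacle} and of the interior parabolic estimates for \eqref{eq:main}. A \emph{germ} in an open set is an $M$-Lipschitz function $w$, with values in $[0,1]$, such that $\calL w+f(x,w)\ge\sigma$ weakly in $\{w>0\}$. Since $f(x,0)=0$, a germ is a stationary subsolution. We call a point $z$ \emph{$\ell$-favorable} if $a\ge1-1/\ell$ on $B_\ell(z)$.

\begin{lemma}\label{lem:ign}
For all $\rho\ge1$ and $\delta>0$ there are $\ell\ge\rho$ and $T$ such that the following holds in every landscape. Let $z$ be $\ell$-favorable, and let $w$ be a germ in $B_\ell(z)$ that exceeds $h/2$ somewhere in $B_\rho(z)$. Let $p$ be a solution of \eqref{eq:main} with values in $[0,1]$ such that $p(t,\cdot)\ge w$ in $B_\ell(z)$ for all $t\ge0$. Then $p(t,\cdot)\ge1-\delta$ on $B_\rho(z)$ for all $t\ge T$.
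\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $z=0$ and $\ell_n\to\infty$ for which the conclusion fails at times $t_n\to\infty$. The set $\calN$ is compact for local smooth convergence. Shift time by $t_n$ and extract a subsequence. We obtain, for some $N\in\calN$ and for $a\equiv1$, a germ $w\not\equiv0$ in $\RR^d$ and an entire solution $p\ge w$ with $p(0,\cdot)\not\equiv1$.

The solution $q$ issued from $w$ increases in time to a stationary solution $V$. By comparison, $q(t,\cdot)\le p(0,\cdot)$ for all $t$, so $V\not\equiv1$. Since $w$ is not a solution, the strong maximum principle gives $V>w$ everywhere.

We claim that $V$ is stable. If not, in some ball there is a principal Dirichlet eigenfunction $\varphi>0$ with $\calL\varphi+\partial_pf(\lambda,1,V)\varphi=\mu\varphi$ and $\mu>0$. For small $\delta'>0$, the function $V-\delta'\varphi$ is a supersolution in this ball and lies above $w$. Then $q\le V-\delta'\varphi$ there at all times, which contradicts $q\to V$. So $V$ is stable and differs from $0$ and $1$, which contradicts (H3).
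\end{proof}

The conclusion remains true if $\ell$ is increased.

\begin{lemma}\label{lem:bubble}
There is $\rho_0$ such that, if $z$ is $\rho_0$-favorable, there is a germ in $\RR^d$ supported in $\overline B_{\rho_0}(z)$ whose maximum lies in $(h,1-\tau)$.
\end{lemma}

\begin{proof}
Let $F(x,w)=\int_0^wf(x,p)\,dp$. Minimize $\int N^2(\frac12|\nabla w|^2-F(x,w)+\sigma w)$ over the nonnegative $w\in H_0^1(B_{\rho_0}(z))$. Test with a function equal to $1$ on $B_{\rho_0-1}(z)$. Since $N$ is bounded above and below and $\sigma<\int_0^1f(\lambda,1,p)\,dp$, the minimum is negative for large $\rho_0$. As $F\le0$ on $[0,h]$, the minimizer exceeds $h$ somewhere. It solves $\calL w+f(x,w)=\sigma\one_{\{w>0\}}$ in the ball and is uniformly Lipschitz, as in Lemma~\ref{lem:obstacle}; we take $M$ above this Lipschitz constant too. At its maximum $f(x,w)\ge\sigma$, so $w<1-\tau$.
\end{proof}

\subsection{A renormalization argument}\label{subs:renorm}

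Choose $\eps\in(0,1)$ with $\eps\sup|\partial_af(\lambda,\cdot,\cdot)|\le\sigma$. Let $\omega^-$ be obtained from $\omega$ by lowering all marks of $\Pi_1$ by $\eps$ and deleting the points whose mark is no longer positive. Let $\xi$ and $\xi'$ be Poisson processes on $\RR^d\times(1-\eps,1)$ with intensity $\frac12\nu_1\,dy\,dm$, independent of each other and of $\omega$. Let $\omega^+$ be $\omega^-$ with $\xi$ and $\xi'$ added to the first component.

Then $\omega^+$ has the law of $\omega$, and we prove the theorem in the landscape $\omega^+$. The three landscapes have the same $N$, and
\begin{equation}\label{eq:coupling}
f(\lambda,a^+,p)\ge f(\lambda,a^-,p)\ge f(\lambda,a,p)-\sigma.
\end{equation}
We say that $\xi$ \emph{favors $z$ at range $\ell$} if $\sup_{(y,m)\in\xi}m\phi(\cdot-y)\ge1-1/\ell$ on $B_{\ell+1}(z)$, and similarly for $\xi'$. This event has positive probability, depends only on the points centered in $B_{\ell+2}(z)$, and makes $z$ an $\ell$-favorable point of $\omega^+$.

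We choose the parameters in the following order: a small $\delta$; a radius $r\ge\rho_0+\ell_1+2\ell_0$ as in Proposition~\ref{prop:dense}; the constants $\ell,T$ of Lemma~\ref{lem:ign} for $(r,\tau)$; a large $L$; and a time $T_0$. For $k\in\ZZ^d$, put
\[
z_k=10dL\,k,\qquad D_k=\big(z_k+[-L,L)^d\big)\cap\ZZ^d.
\]

For $y\in\ZZ^d$, let $U^y$ be the function $U_{2\sigma}$ of the landscape $\omega$, for the annulus $y+\Omega$. By \eqref{eq:coupling}, it is a germ in $y+\Omega$ for both $\omega^-$ and $\omega^+$. Let $u^y$ solve \eqref{eq:main} in $y+\Omega$ for the landscape $\omega^-$, with initial datum $0$ and with boundary values $1-\tau$ on the inner sphere and $0$ on the outer one.

The function $u^y$ increases in time. By \eqref{eq:coupling}, its limit belongs to the class that defines $U^y$, so it lies above $U^y$. The inequality is strict in $y+\Omega$ by the strong maximum principle. We can therefore choose $T_0$ such that, with probability at least $1-\delta$,
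\begin{equation}\label{eq:T0}
u^y(T_0,\cdot)\ge U^y\quad\text{on }\{r+1\le|x-y|\le R-1\}.
\end{equation}

\begin{definition}
A point $y\in D_k$ is \emph{fertile} if \eqref{eq:T0} holds and $U^y$ touches at least $2\alpha L^d$ points of $D_{k'}$ for each nearest neighbor $k'$ of $k$. The site $k$ is \emph{good} if the following two conditions hold.
\begin{itemize}
\item[(G1)] If $k'=k$ or $k'$ is a neighbor of $k$, at most $\alpha L^d$ points of $D_{k'}$ are not fertile.
\item[(G2)] For each fertile $y\in D_k$ and each neighbor $k'$, some fertile $z\in D_{k'}$ is touched by $U^y$ and favored by $\xi$ at range $\ell$.
\end{itemize}
\end{definition}

Fertility depends only on $\omega$. By Proposition~\ref{prop:dense}, it fails with probability at most $(2d+1)\delta$. By Markov's inequality, (G1) fails with probability at most $C(d)\delta/\alpha$.

Condition on an $\omega$ satisfying (G1). For each pair $(y,k')$ in (G2), at least $\alpha L^d$ points of $D_{k'}$ are both fertile and touched by $U^y$. Among them, $c_1L^d$ are at mutual distances larger than $2\ell+4$, and these are favored independently. So (G2) fails with conditional probability at most $C(d)L^de^{-c_2L^d}$. Here $c_1,c_2>0$ depend on $r$ but not on $L$.

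Whether $k$ is good depends only on $(\omega,\xi)$ in $z_k+[-32dL,32dL]^d$. Taking $\delta$ small and then $L$ large, we can apply Proposition~\ref{prop:perco} to the good sites. Let $\calC$ be their infinite cluster. It is independent of $\xi'$.

\begin{lemma}\label{lem:relay}
Let $k$ be good, let $k'$ be a neighbor of $k$, and let $y\in D_k$ be fertile. Suppose that a solution $p$ in $\omega^+$ satisfies $p\ge1-\tau$ on $B_r(y)$ for all $t\ge t_0$. Then there is a fertile $z\in D_{k'}$ such that $p\ge1-\tau$ on $B_r(z)$ for all $t\ge t_0+T_0+T$.
\end{lemma}

\begin{proof}
Take $z$ from (G2). By comparison, $p(t_0+t,\cdot)\ge u^y(t,\cdot)$. By \eqref{eq:T0}, $p\ge U^y$ on $B_\ell(z)$ for all $t\ge t_0+T_0$. Since $z$ is touched, the germ $U^y$ exceeds $h$ somewhere in $B_r(z)$, by Lemma~\ref{lem:obstacle}. Now apply Lemma~\ref{lem:ign}.
\end{proof}

\subsection{Passage times}\label{subs:time}

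Lemma~\ref{lem:relay} already yields linear growth. To define a speed we need canonical relays. Let $\rho'=10d^2L$. The ball $B_{\rho'}(z_k)$ contains the \emph{cell} $z_k+[-5dL,5dL)^d$ and all balls $B_r(y)$ with $y\in D_k$. Let $\ell',T'$ be given by Lemma~\ref{lem:ign} for $(\rho',\tau)$. We call $k$ a \emph{hub} if $k\in\calC$ and $\xi'$ favors $z_k$ at range $\ell'$.

Let $k$ be a hub, and suppose that $p(t_0,\cdot)\ge1-\tau$ on $B_r(y)$ for some $y\in D_k$. Then $p$ stays above the germ of Lemma~\ref{lem:bubble} centered at $y$. By Lemma~\ref{lem:ign}, $p\ge1-\tau$ on $B_{\rho'}(z_k)$ for all $t\ge t_0+T'$.

For a hub $k$, let $p_k$ be the release with initial datum $(1-\tau)\one_{B_{\rho'}(z_k)}$. For two hubs, define
\[
\calT(k,k')=\inf\{t\ge0:\ p_k\ge1-\tau\text{ on }[t,\infty)\times B_{\rho'}(z_{k'})\}.
\]
By comparison, $\calT(k,k'')\le\calT(k,k')+\calT(k',k'')$. By (G1), $D_k$ contains a fertile point. The previous paragraph and Lemma~\ref{lem:relay} therefore give
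\[
\calT(k,k')\le2T'+(T_0+T)\,d_{\calC}(k,k').
\]

For arbitrary $k\in\ZZ^d$, let $\tilde k$ be the nearest hub, with ties broken in a translation-covariant way, and set $\calT(k,k')=\calT(\tilde k,\tilde k')$. From here on, constants may depend on $r$, $L$ and $T_0$. By Proposition~\ref{prop:perco}, except with exponentially small probability, $\calC$ has at least $u/C$ sites within distance $u$ of $k$. Since $\xi'$ is independent of $\calC$, the distance $|k-\tilde k|$ has an exponential tail. A union bound over $\tilde k$ and $\tilde k'$ then gives
\begin{equation}\label{eq:tail}
\PP(\calT(k,k')>u)\le Ce^{-u/C}\qquad\text{for }u\ge C(1+|k-k'|).
\end{equation}

The triple $(\omega,\xi,\xi')$ is mixing under translations. By Kingman's theorem \cite{King}, $\calT(0,jk)/j$ converges almost surely and in $L^1$, as $j\to\infty$, to a constant $\mu(z_k)\le C|k|$. The function $\mu$ is subadditive and positively homogeneous, so it extends to a finite convex function on $\RR^d$.

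By \eqref{eq:tail} and the Borel--Cantelli lemma, for each $\delta'>0$, both $\calT(k,k')$ and $\calT(k',k)$ are at most $C\delta'|k|$ whenever $|k|$ is large and $|k-k'|\le\delta'|k|$. Approximating by finitely many rays, as in \cite{CD}, we get almost surely
\begin{equation}\label{eq:shape}
\calT(0,k)=\mu(z_k)+o(|k|).
\end{equation}

The set $\calB=\{\mu\le1\}$ is deterministic, closed and convex, and it is a neighborhood of $0$. Let $B$ be a closed ball in its interior. By \eqref{eq:shape}, for large $t$ we have $p_{\tilde0}(t,\cdot)\ge1-\tau>3/4$ on $B_{\rho'}(z_k)$ for every hub with $z_k\in tB$. By the ergodic theorem, these hubs have positive density. So $p_{\tilde0}$ satisfies the inequality in \eqref{eq:inner} for every ball contained in $\calB$.

In particular $c(\lambda)>0$. This holds for every $\lambda>\lambda_c$, so $c(\lambda^-)\ge c(\lambda_0)>0$.

\subsection{Identification of the speed}

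\begin{proposition}\label{prop:speed}
The set $\calB$ contains $B_{c(\lambda_0)}$.
\end{proposition}

\begin{proof}
Fix a unit vector $e$ and $0<c<c(\lambda_0)$. Since $\calB$ is closed and convex, it is enough to find $x\in\calB$ with $x\cdot e\ge c$.

Let $v_n$ be the maintained release at the parameter $\lambda_0$ in the landscape $\omega$. By \eqref{eq:c} and the second point of Lemma~\ref{lem:basic}, the following holds with probability tending to $1$ as $n\to\infty$: there are integers $t_j\to\infty$ and points $x_j$ with
\[
v_n(t_j,x_j)>h,\qquad x_j\cdot e\ge ct_j.
\]
Fix $n\ge\rho'$ such that, with positive probability, this holds and $0\in\calC$. Let $\ell''\ge\ell'$ and $T''$ be given by Lemma~\ref{lem:ign} for $(n,\tau)$. We also require that $\xi'$ favor $0$ at range $\ell''$, which is an independent event. We work on the intersection of these events.

There, $0$ is a hub, and Lemmas~\ref{lem:bubble} and~\ref{lem:ign} give $p_0\ge1-\tau$ on $B_n$ for $t\ge T''$. By \eqref{eq:margin} and \eqref{eq:coupling},
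\[
f(\lambda,a^+,v_n-\eta)\ge f(\lambda_0,a,v_n)+3\sigma\qquad\text{where }v_n>\eta.
\]
This has two consequences. First, $(v_n-\eta)_+$ is a subsolution outside $\overline B_n$ for $\lambda$ and $\omega^+$, so that
\begin{equation}\label{eq:follow}
p_0(T''+t,\cdot)\ge(v_n(t,\cdot)-\eta)_+.
\end{equation}
Second, since $\partial_tv_n\ge0$, the function $(v_n(t_j,\cdot)-\eta)_+$ is a germ for $\omega^+$ outside $\overline B_{n+1}$.

By Lemma~\ref{lem:basic}, $|x_j|\le Ct_j$, and $x_j$ is joined to $\overline B_n$ by a path in the open set $\{v_n(t_j,\cdot)>h\}$. We may assume that this path goes from cell to cell through their faces. By Proposition~\ref{prop:perco} and the Borel--Cantelli lemma, the component of a distant site $k$ in $\ZZ^d\setminus\calC$ has diameter $O(\log|k|)$. So the path meets the cell of some $k_j\in\calC$ with $|z_{k_j}-x_j|=O(\log t_j)$.

The $k_j$ can be chosen as functions of $(\omega,\xi)$, and they tend to infinity. Since $\xi'$ is independent, almost surely infinitely many of them are hubs. For such $j$, the germ above exceeds $h-\eta\ge h/2$ somewhere in $B_{\rho'}(z_{k_j})$. By \eqref{eq:follow} and Lemma~\ref{lem:ign},
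\[
\calT(0,k_j)\le t_j+T''+T'.
\]
By \eqref{eq:shape}, any limit point $x$ of $z_{k_j}/t_j$ along these $j$ satisfies $\mu(x)\le1$. It also satisfies $x\cdot e\ge c$.
\end{proof}

\subsection{Gathering the results}\label{subs:gather}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
We have shown that $p_{\tilde0}$ satisfies \eqref{eq:inner} with $c(\lambda_0)$ in place of $c(\lambda^-)$. It remains to see that the same release works for every $\lambda_1\in(\lambda_0,\lambda)$.

Let $E_n$ be the event that the release with initial datum $(1-1/n)\one_{B_n}$ satisfies \eqref{eq:inner} with $c(\lambda_1)$ in place of $c(\lambda^-)$. This event concerns only the landscape, and it is preserved when points are added to $\Pi_1$. The preceding argument, run with $\lambda_1$ in place of $\lambda_0$, shows that $\PP(E_n)\to1$.

Return to the construction made for $\lambda_0$, and consider $E_n$ in $\omega^+$. Choose $n\ge\rho'$ with $\PP(E_n\cap\{0\in\calC\})>0$, and let $\ell''\ge\ell'$ be given by Lemma~\ref{lem:ign} for $(n,1/n)$. Apply the Harris inequality \cite[Chapter 20]{LP} to $\xi'$, given $(\omega,\xi)$. With positive probability, $E_n$ holds, $0\in\calC$, and $\xi'$ favors $0$ at range $\ell''$.

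By ergodicity, almost surely the translate of this event by some $z_k$ occurs. Then $k$ is a hub, so $p_{\tilde0}$ reaches it in finite time. By Lemmas~\ref{lem:bubble} and~\ref{lem:ign}, $p_{\tilde0}$ later exceeds $1-1/n$ on $B_n(z_k)$. Property \eqref{eq:inner} is not affected by a fixed shift in space and time. Hence $p_{\tilde0}$ satisfies it with $c(\lambda_1)$.

Let $\lambda_1$ increase to $\lambda$ along a sequence. Finally, choose $\rho$ such that $B_\rho$ contains the initial support of $p_{\tilde0}$, and apply the comparison principle.
\end{proof}

\subsection{Checking the hypotheses}\label{subs:examples}

\begin{proof}[Proof of Proposition~\ref{prop:H3}]
For the first case we use a theorem of Liu, Wang, Wei and Wu \cite[Theorem 1.4]{LWWW}. If $f_*\in C^1(\RR)$ has finitely many zeros, all simple, and if $u''+f_*(u)=0$ has no bounded nonconstant stable solution on $\RR$, then every bounded stable solution of $\Delta u+f_*(u)=0$ in $\RR^d$ is constant.

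Let $f_*$ be $f(\lambda,1,\cdot)$, extended affinely outside $[0,1]$. A bounded nonconstant stable solution on $\RR$ would be monotone, and would join two zeros at which a primitive of $f_*$ takes the same value. There is no such pair of zeros. The middle zero is unstable, so (H3) holds for $\beta=0$.

Now suppose that $\beta_n\to0$, that $\lambda_n$ converges, and that $V_n$ is a stable solution other than $0$ and $1$. By comparison with the ordinary differential equation, $V_n$ takes a value in $[h,1-h]$, with $h$ independent of $n$. After translation, a subsequence converges to a stable solution for $\beta=0$ that takes such a value. This is a contradiction.

In the second case $d=2$, so there are cutoff functions $\chi\in C_c^\infty(\RR^2)$, increasing to $1$, with $\int|\nabla\chi|^2\to0$. Let $V$ be stable, and test stability with $V\chi$. For the cubic $f_*$ we have $pf_*'(p)-f_*(p)=p^2(1+\theta-2p)$. Using the equation, we get
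\[
\int N^2V^3(1+\theta-2V)\chi^2\le\int N^2V^2|\nabla\chi|^2.
\]
So $V\le1/4$ implies $V\equiv0$. Also, $V\ge3/4$ implies $V\equiv1$, by comparison with the ordinary differential equation.

Thus, if the claim failed along a sequence $\theta_n\to0$, translation and compactness would give $N\in\calN$ and a solution of $\calL V=-V^2(1-V)\le0$ with $V(0)\in[1/4,3/4]$. Multiplying by $N^2(1-V)\chi^2$ gives $\int N^2\chi^2|\nabla V|^2\le4\int N^2|\nabla\chi|^2\to0$. So $V$ is constant, hence equal to $0$ or $1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubic}]
Hypotheses (H1) and (H2) are clear, and (H3) follows from Proposition~\ref{prop:H3}. Lemmas~\ref{lem:ign} and~\ref{lem:bubble} also apply to the reaction $f_*(q)=q(1-q)(q-\theta_*)$, for which every point may be regarded as favorable. They give a compactly supported stationary subsolution such that the solution $q$ issued from it increases to $1$, locally uniformly in space and uniformly in $N$.

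If $\lambda\ge1-\theta_*$, then $f\ge f_*$, so large balls are not enclosed by barriers. Hence $\lambda_c\le1-\theta_*$.

Now let $\lambda=\theta_*$, and take $h$ as in Lemma~\ref{lem:basic}. Where $a=0$, the function $1-p$ solves the equation with reaction $f_*$. Center $q$ at $z$, and fix a time at which $q\ge1-h/2$ on $B_2(z)$. For large $\ell$, uniformly in $N$, the corresponding solution $q_\ell$ with zero boundary values on $\partial B_\ell(z)$ is at least $1-h$ on $B_2(z)$ at that time. It is increasing in time. So, if $a=0$ on $B_\ell(z)$, then $w_z=1-q_\ell$ is a stationary supersolution of \eqref{eq:main}, equal to $1$ outside $B_\ell(z)$ and at most $h$ on $B_2(z)$.

The points $z\in\ZZ^2$ with $a=0$ on $B_\ell(z)$ form a finitely dependent percolation, whose density tends to $1$ as $\nu_1\to0$. For small $\nu_1$, almost surely they contain a circuit around $B_{r+\ell}$ for every $r$. Let $w$ be the minimum of the $w_z$ over this circuit. The function equal to $w$ inside the circuit and to $\min(w,h)$ outside is a supersolution, and it equals $1$ on $B_r$. So $V_r\le h$ far away, and $V_r$ is a barrier by Lemma~\ref{lem:basic}. Hence $\lambda_c\ge\theta_*$.
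\end{proof}

\section{Discussion and extensions}\label{sec:dis}

\subsection{Summary of the results}

For equation \eqref{eq:main}, the absence of barriers at one value of the fitness parameter implies linear spreading at every larger value. Robustness under small deformations and the OSSS inequality show that the invaded set has positive density (Proposition~\ref{prop:thin}). Isotropy makes this density nearly deterministic (Proposition~\ref{prop:dense}). A dense invasion then meets enough patches of good habitat to restart itself at a fixed scale (Lemma~\ref{lem:relay}).

\subsection{The case of a homogeneous reaction}

Hypothesis (H3) and the monotonicity in $a$ are used only in Section~\ref{sec:spread}. Proposition~\ref{prop:dense} therefore also holds for the model of \cite{Barton,NSV}, in which $f$ does not depend on $x$ and only $N$ is random. In that model, above the blocking threshold, a large maintained release occupies a positive fraction of space in every direction, with high probability. We have not proved that it does so at positive speed. What is missing is a substitute for Lemma~\ref{lem:ign} that acts only on $N$.

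\subsection{Open questions}

Our threshold is that of bounded releases. A front starting from a half-space invades at least as easily, and we do not prove that its threshold is the same. We give no tail estimate for the size of the blocked region when $\lambda<\lambda_c$, and we say nothing about $\lambda=\lambda_c$. We expect $c(\lambda)$ to be continuous above $\lambda_c$, which would remove the exceptional set from the shape theorem. Finally, the proof relies on isotropy. In an anisotropic landscape, some directions may be blocked while others are not, as happens in periodic domains \cite{DR}.

\end{document}
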